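\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[Quadrature Domains and the Connectedness Locus]{Quadrature Domains and the Polynomial Connectedness Locus}
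\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study conformal matings of polynomials with cusped Fuchsian and reflection groups. Our main result is that, in every degree, mating is a bijection from the connectedness locus of polynomials onto the connectedness locus of Schwarz maps, after removing from each side the maps that are degenerate at a cycle of period one or two. Nothing is assumed about critical orbits, renormalization, or local connectivity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Sullivan's dictionary pairs the simultaneous uniformization of two Fuchsian groups with the mating of two polynomials. One may also try to glue a polynomial to a group. Lazebnik \cite{Laz} did so for $z^2+c$ with $-3/4<c<1/4$ and the group generated by $z\mapsto-1/z$ and $z\mapsto z+2$, and obtained the Schwarz function of a quadrature domain. Two questions lie behind this and related work. Which polynomials can be mated with a given group? And if a map behaves like the group on its escaping set, is it always a mating with a polynomial? We need some terminology to state our answers.

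Fix $d\geq2$, and consider the ideal polygon in $\D$ with vertices at the $(d+1)$st roots of unity. Outside the polygon define $\rho^-$ by reflecting each half-plane in the side that bounds it, and let $\rho^+:=\overline{\rho^-}$. The branches of $\rho^+$ generate the Fuchsian group $\Gamma_d$ of \cite{Laz}, and $\Gamma_2$ is conjugate to the group above. We also allow quotients of $\rho^\pm$ by rotations, and quasiconformal deformations of these. We call all of them \emph{group maps} (Definition \ref{group_map}). They encode the ideal polygon reflection groups, the Hecke groups, and the groups uniformizing punctured spheres; see \cite{LLM}. When the group map reverses orientation, the words ``polynomial'' and ``meromorphic'' are to be read as ``anti-polynomial'' and ``anti-meromorphic''.

A \emph{Schwarz map} for a group map $\rho$ is a meromorphic map $\sigma$ whose dynamics outside a continuum $K(\sigma)$ is conformally conjugate to $\rho$ (Definition \ref{schwarz_map}). It is a \emph{conformal mating} of $\rho$ with a polynomial $p$ if, roughly, its dynamics on $K(\sigma)$ is that of $p$ on the filled Julia set $K(p)$ (Definition \ref{mating}).

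\begin{thmx}\label{A}
Let $\rho$ be a group map of degree $d$. Let $p$ be a polynomial of degree $d$ with connected Julia set and with no indifferent cycle of period $1$ or $2$. Then there is a conformal mating $p\sqcup\rho$.
\end{thmx}

The excluded polynomials lie in a real algebraic hypersurface. The theorem applies to infinitely renormalizable polynomials, to polynomials with Cremer or Siegel cycles of period at least $3$, and to Julia sets that are not locally connected or have positive area.

A domain $\Omega$ is a \emph{quadrature domain} if the function $\overline z$ on $\partial\Omega$ extends meromorphically, in the usual sense, to $\Omega$ \cite{AS}. The extension is the \emph{Schwarz function} of $\Omega$, and its conjugate is the \emph{Schwarz reflection}.

\begin{cor}\label{qd}
If $\rho=\rho^-$, then $p\sqcup\rho$ is the Schwarz reflection of a disjoint union of simply connected quadrature domains. If $\rho=\rho^+$ and $p$ is monic and real, then $p\sqcup\rho$ is the Schwarz function of such a union.
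\end{cor}

Our second result is the converse. It is an analogue of the Douady--Hubbard straightening theorem for maps whose fundamental annulus is pinched. Let $\mathcal C_d^*$ be the set of monic centered polynomials as in Theorem \ref{A}. A Schwarz map has finitely many \emph{cusps}, which correspond to the vertices of the polygon and have period $1$ or $2$. Let $\mathcal S^*(\rho)$ be the set of normalized Schwarz maps whose cusps repel the nearby points of $K(\sigma)$, and whose other cycles of period $1$ or $2$ are not indifferent.

\begin{thmx}\label{B}
Every $\sigma\in\mathcal S^*(\rho)$ is the conformal mating of $\rho$ with exactly one monic centered polynomial. The map $p\mapsto p\sqcup\rho$ is a bijection $\mathcal C_d^*\to\mathcal S^*(\rho)$.
\end{thmx}

Let us compare this with earlier work. The mating phenomenon for Schwarz reflections was found by Lee, Lyubich, Makarov and Mukherjee \cite{LLMM}, and was developed in \cite{LMMN} and, for Fuchsian groups, in \cite{Laz,MM}. The closest results are those of Luo, Lyubich and Mukherjee \cite{LLM}. They construct the mating and the corresponding bijection in two cases: for geometrically finite maps, and for finitely renormalizable maps with all cycles repelling. For the other maps with all cycles repelling, they match the \emph{combinatorial classes} on the two sides. Theorem \ref{B} lifts this matching to the maps themselves. In particular, such a class of Schwarz maps is a single point exactly when the corresponding class of polynomials is. The analytic obstacle to treating general polynomials is discussed in \cite{LMM1,LMM2}.

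Matings were first realized, as correspondences, by Bullett and Penrose \cite{BP}. Their case of quadratic polynomials and the modular group is understood through the work of Bullett and Ha\"issinsky \cite{BH}, Bullett and Lomonaco \cite{BL}, and Petersen and Roesch \cite{PR}. The passage from a Schwarz map to an algebraic correspondence is described in \cite{LLM}.

The difficulty in both theorems is that repelling cycles of $p$ correspond to parabolic points of the group, so that no quasiconformal surgery is possible. Following Ha\"issinsky \cite{H} and \cite{LMMN}, we use David homeomorphisms. We must then show that the set of orbits coming exponentially close to a cusp has exponentially small area. This follows from Koebe's theorem if the critical orbits stay away from the cusps. We prove it with no condition on them, by comparing the first entry maps to neighborhoods of different depths. For Theorem \ref{B} we need this estimate uniformly along a degenerating sequence of complex structures. It turns out to depend on a single modulus $W$, which we bound by proving an inequality of the form $\sqrt W\leq C+\frac12\sqrt W$.

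The paper is organized as follows. Section \ref{group_sec} compares $\rho$ with a power map. Section \ref{dyn_sec} introduces Schwarz maps, and Section \ref{def_sec} defines conformal mating. In Section \ref{top_sec} we construct puzzle pieces shrinking to the cusps. Sections \ref{david_sec} and \ref{straight_sec} prove Theorems \ref{A} and \ref{B} respectively, and Section \ref{remarks_sec} describes what is left open.

\section{Group Structure}\label{group_sec}

\begin{definition}\label{group_map}
Let $q$ divide $d+1$. The maps $\rho^\pm$ descend under $w\mapsto w^q$ to maps $\rho:\D\setminus\Pi\to\D$, where $\Pi$ is the image of the open polygon. We call these \emph{regular} group maps of degree $d$. A \emph{group map} is a conjugate $\tau\circ\rho\circ\tau^{-1}$ of a regular one which is again piecewise holomorphic or anti-holomorphic. Here $\tau$ is a quasiconformal homeomorphism of $\D$ fixing $0$, and $\Pi$ is replaced by $\tau(\Pi)$.
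\end{definition}

\begin{notation}
We let $m(w):=w^d$ or $\overline w^d$, according to the orientation of $\rho$. We write $\dil\phi\geq1$ for the pointwise dilatation of a map $\phi$. Put $w=\exp(2\pi iq\zeta/(d+1))$, so that the vertices of $\Pi$ correspond to the integers $\zeta=j$. Near a vertex we use coordinates $(t,\theta)$ given by
\[ \zeta=j+d^{-t}e^{i\theta}/\sqrt2 . \]
For $s\geq1$, we let $S(s)\subset\D$ be the union over the vertices of the sectors $\{t\geq s,\ \pi/4\leq\theta\leq3\pi/4\}$. Thus $m(S(s+1))=S(s)$.
\end{notation}

David extensions of the conjugacy between $m$ and $\rho$ on the unit circle $\T$ are constructed in \cite{LMMN}. We need an extension that remains a conjugacy away from the sectors.

\begin{prop}\label{H}
Let $\rho$ be regular. There is a homeomorphism $H$ of $\overline\D$ that fixes $0$, commutes with complex conjugation, and is locally quasiconformal in $\D$, with the following properties for some compact $L\subset\D$ and constants $t_0,a,C$.
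\begin{enumerate}
\item $\rho\circ H=H\circ m$ on $\D\setminus(L\cup S(t_0))$, and $\Pi\subset H(L\cup S(t_0))$.
\item $H$ maps each sector of $S(t_0)$ into a horodisc at its vertex. In a conformal coordinate $u$ in which the horodisc is the upper half-plane, it is given by
\begin{equation}\label{formula} u=(a+t)\,e^{i(3\pi/2-2\theta)} . \end{equation}
In particular $\dil H=2(a+t)\log d$ on $S(t_0)$.
\item If $t\geq t_0$ and $\dil H(w)>Ct$, then the $m$-orbit of $w$ meets $S(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat $\rho=\rho^-$ with $q=1$, and make all choices compatibly with the symmetries of $\Pi$. The same $H$ then serves for $\rho^+$, and it descends to the quotients.

Let $T_j$ be the triangle $\{0<y\leq\min(x-j,j+1-x)\}$, where $\zeta=x+iy$. The map $m$ sends $T_j$ by a similarity onto a triangle containing all the other $T_i$. Next take congruent horodiscs at the vertices of $\Pi$, slightly larger than those for which neighbors are tangent. Let $T_j'$ be the curvilinear triangle between $\T$ and the horodiscs at the vertices $j$ and $j+1$. Then $\rho$ sends $T_j'$ onto the other component of the complement of these two horodiscs, which contains all the other $T_i'$.

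At each vertex choose a M\"obius coordinate $u$ in which the horodisc is the upper half-plane and the two sides of $\Pi$ lie on $\operatorname{Re}u=\pm1/2$. The adjacent sides of the triangles $T_i'$ are then $u=\pm(a+t)$, $t\geq0$, for some $a>1/2$. Define $H$ by \eqref{formula} on the sides of the triangles $T_j$, and on $S(t_0)$ for a large $t_0$. Both $m$ and $\rho$ exchange the two sides at a vertex and lower $t$ by one. Hence
\begin{equation}\label{sides} \rho\circ H=H\circ m\quad\text{on the sides of the triangles, for }t\geq1 . \end{equation}
Removing the triangles and $S(t_0)$ from $\D$ leaves a relatively compact Jordan domain whose boundary is piecewise smooth with nonzero angles. The same holds in the target, so $H$ extends over this domain as a bi-Lipschitz map.

Let $R_j:=m(T_j)\setminus\bigcup_iT_i$ and $R_j':=\rho(T_j')\setminus\bigcup_iT_i'$. Each has $d-1$ ideal vertices. Define $H_j:R_j\to R_j'$ to be $H$ on the sectors of $S(t_0)$ at these vertices and on the sides of the $T_i$, and to be $\rho\circ H\circ(m|_{T_j})^{-1}$ on the rest of $\partial R_j$. These values match by \eqref{sides}. Extend $H_j$ over the remaining compact part as a bi-Lipschitz map.

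Every point of $\bigcup T_j$ visits triangles $T_{j_1},\dots,T_{j_n}$ under $m$, and then lands in $R_{j_n}$. The same holds for $\rho$ and the $T_j'$, because the images of $\Pi$ under the reflection group tile $\D$. Grouping points by itinerary gives two locally finite decompositions with the same combinatorics. On each cell put $H:=\rho^{-n}\circ H_{j_n}\circ m^n$, where the branch of $\rho^{-n}$ is given by the itinerary. By \eqref{sides} these maps agree on common edges. The sets of points whose itineraries begin with a given word shrink uniformly as the word grows, on both sides. So $H$ extends to a homeomorphism of $\overline\D$.

The relation $\rho\circ H=H\circ m$ holds on the cells with $n\geq2$. It holds outside a compact set on those with $n=1$, since $H_j=H$ on the sectors. This gives (1). Property (2) holds by construction. Finally $\dil H=(\dil H_{j_n})\circ m^n$ on each cell, which gives (3).
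\end{proof}

\section{Dynamics of Schwarz Maps}\label{dyn_sec}

\begin{definition}\label{schwarz_map}
Let $\rho$ be a group map. Let $\psi:\D\to\Ch$ be univalent, with $\psi(w)=1/w+O(w)$ at $0$, and suppose that $\psi|_\Pi$ has a limit at each vertex. A \emph{Schwarz map} is a continuous map $\sigma:\Ch\setminus\psi(\Pi)\to\Ch$, meromorphic in the interior of its domain, such that $\sigma\circ\psi=\psi\circ\rho$ and such that $\sigma$ maps $\Ch\setminus\psi(\D)$ into itself. We regard $\psi$ as part of the data.

The \emph{escaping set} of $\sigma$ is $I(\sigma):=\psi(\D)$, and its \emph{filled Julia set} is $K(\sigma):=\Ch\setminus I(\sigma)$. The limits of $\psi|_\Pi$ at the vertices are the \emph{cusps}. They form a finite set $\Sigma$ of fixed points of $\sigma^2$.
\end{definition}

This is the connectedness locus of the Schwarz reflections and B-involutions of \cite{LLM}. Different vertices may give the same cusp, as they do for the cardioid and circle of \cite{LLMM}.

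\begin{definition}
We write $\sigma\in\mathcal S^*(\rho)$ if the following two conditions hold.
\begin{enumerate}
\item Every fixed point of $\sigma^2$ in $K(\sigma)\setminus\Sigma$ is attracting or repelling.
\item Every cusp $b$ has a neighborhood that contains the whole forward $\sigma^2$-orbit of no point of $K(\sigma)\setminus\{b\}$.
\end{enumerate}
\end{definition}

For the rest of this section $\rho$ is regular. The lifts of a fixed smooth path under the iterates of $\rho$ have bounded hyperbolic length, because $\rho^\pm$ are piecewise isometries. Paths of bounded hyperbolic length that tend to the boundary of a simply connected domain have diameter tending to $0$. We use these two facts repeatedly.

It is convenient to replace $\sigma$ by a map defined on the whole sphere.

\begin{notation}\label{model}
For a Schwarz map $\sigma$, put $K:=K(\sigma)$, $I:=I(\sigma)$, $\Psi:=\psi\circ H$, and
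\[ g:=\sigma\ \text{ on }K,\qquad g:=\Psi\circ m\circ\Psi^{-1}\ \text{ on }I . \]
For a monic centered polynomial $p$ with connected Julia set, put $g:=p$, $K:=K(p)$ and $I:=\Ch\setminus K$. Let $\Psi=\Psi_p:\D\to I$ be the inverse B\"ottcher coordinate, so that $\Psi_p(w)=1/w+O(w)$ and $p\circ\Psi_p=\Psi_p\circ m$.

In both cases we set $f:=g^2$, and a \emph{ray} is the image of a radius under $\Psi$. The rays at the vertices are fixed by $f$. For a polynomial we let $\Sigma$ be the set of their landing points, and we again call these points cusps.
\end{notation}

\begin{prop}\label{g}
In both cases of Notation \ref{model}:
\begin{enumerate}
\item $\Psi$ tends to a cusp at each vertex of $S(t_0)$;
\item $f$ is a quasiregular map of degree $d^2$, and there is a closed set $Z$ with $Z\cap K=\Sigma$ such that $f$ is holomorphic outside $f^{-1}(Z)$;
\item $f$ is injective near each cusp.
\end{enumerate}
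\end{prop}

\begin{proof}
For a polynomial this is standard, so consider a Schwarz map. The sides of $H(S(t_0))$ are horocycles, along which $\rho^2$ lowers $t$ by two. So the accumulation set of $\psi$ along such a side is a connected set of fixed points of $\sigma^2$ in $\partial K$. Those outside $\Sigma$ are isolated, since $\sigma^2$ is holomorphic there and is not the identity on $I$. Hence $\psi$ has a limit along each side. By Lindel\"of's theorem the two limits at a vertex agree, and $\psi$ has the same limit in the region between the two sides. This proves (1).

By Proposition \ref{H}, $g=\sigma$ outside the closed set $Z_0:=\Sigma\cup\Psi(L\cup S(t_0))$. By (1), $g$ is continuous at $\Sigma$. By \eqref{formula}, $\dil g=1+O(1/t)$ on $\Psi(S(t))$. So $\dil g$ is bounded, and (2) holds with $Z:=g(Z_0)\cup g^2(Z_0)$. The degree is read off at $\infty$.

The dilatation of $f$ tends to $1$ at a cusp $b$. If the local degree at $b$ were at least $2$, we would have $|f(z)-b|=O(|z-b|^{3/2})$. Then $b$ would attract a whole neighborhood, which is impossible because $b\in\partial I$.
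\end{proof}

\begin{prop}\label{landing}
Every repelling periodic point $x\notin\Sigma$ of $f$ is the landing point of a periodic ray.
\end{prop}

\begin{proof}
For polynomials see \cite[\S18]{M}. We adapt the argument to a Schwarz map.

First, every periodic ray lands. For the rays at the vertices this is Proposition \ref{g}. Any other cycle of radii avoids $L\cup S(t_0)$ near $\T$, so the fundamental segments of the ray have bounded hyperbolic length in $I$. The ray therefore accumulates on a connected set of periodic points of bounded period, which is a single point.

Now let $k$ be even with $\sigma^k(x)=x$. Let $h$ be the local inverse of $\sigma^k$ at $x$, and let $O$ be a small disc about $x$ with $\overline{h(O)}\subset O$. Call the points of the finite set $\sigma^{-n}(\infty)$ \emph{centers of generation $n$}. For $n\geq1$, each of them is joined in $I$ to a center of generation $n-1$ by a path of bounded hyperbolic length. If $y\in O\cap I$, the points $h^j(y)$ stay at bounded hyperbolic distance from centers. So $O$ contains centers of arbitrarily large generation $n$.

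Fix such an $n$, large. If $y\in O$ is a center of generation $n$, then $h(y)$ has generation $n+k$. It is joined to a center $\Theta(y)$ of generation $n$ by a path so small that it stays in $O\cap I$. The map $\Theta$ acts on a finite set, so $\Theta^r(y)=y$ for some $y$ and $r\geq1$. Concatenating images of these paths under iterates of $h$ gives a path $\pi\subset O\cap I$ from $y$ to $h^r(y)$.

The curve $\gamma:=\bigcup_{j\geq0}h^{rj}(\pi)$ lands at $x$. In the coordinate $\zeta$, the curve $\Psi^{-1}(\gamma)$ is invariant under an affine contraction, so it ends at a periodic point of $m$ on $\T$. By Lindel\"of's theorem applied to $\psi$, the ray at this point lands at $x$.
\end{proof}

\section{Conformal Mating Definition}\label{def_sec}

A \emph{David homeomorphism} is an orientation-preserving homeomorphism $\phi$ of class $W^{1,1}_{\rm loc}$ such that, for some $C,\alpha>0$, the spherical area of $\{\dil\phi>t\}$ is at most $Ce^{-\alpha t}$ for all $t$. We use the following facts; see \cite{D,T,HK} and \cite[Chapter 20]{AIM}.

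\begin{enumerate}
\item[(D1)] A Beltrami coefficient on $\Ch$ whose dilatation satisfies this inequality is the coefficient of a David homeomorphism. Two David homeomorphisms of a domain with the same coefficient differ by post-composition with a conformal map.
\item[(D2)] If $\phi$ is David, then $\phi$ and $\phi^{-1}$ preserve sets of zero area, and $\phi^{-1}\in W^{1,2}_{\rm loc}$. Post-composing $\phi$ with a quasiconformal map gives a David homeomorphism.
\item[(D3)] A sequence of David homeomorphisms of $\Ch$ with common constants $C,\alpha$ and fixing three points has a subsequence converging uniformly to a David homeomorphism.
\end{enumerate}

We fix once and for all a map $H$ as in Proposition \ref{H}. For a group map $\tau\circ\rho\circ\tau^{-1}$ we use $\tau\circ H$ in its place.

\begin{definition}\label{mating}
Let $p$ be a monic centered polynomial with connected Julia set. A Schwarz map $\sigma$ is a \emph{conformal mating} of $p$ and $\rho$ if there is a David homeomorphism $\phi$ of $\Ch$ such that
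\begin{enumerate}
\item $\phi\circ p=\sigma\circ\phi$ on $K(p)$,
\item $\overline\partial\phi=0$ almost everywhere on $K(p)$, and
\item $\phi\circ\Psi_p=\psi\circ H$ on $\D$.
\end{enumerate}
\end{definition}

\begin{rem}
By (2), $\phi$ is conformal on $\inter K(p)$. If the Julia set is locally connected, then (3) extends to $\T$. In that case $\psi$ and $\phi$ glue $\overline\D$ to $K(p)$ by means of the conjugacy $H|_\T$, so $\sigma$ is also a mating in the sense of \cite{Laz}.

Conditions (2) and (3) prescribe the Beltrami coefficient of $\phi$. By (D1) and the normalization of $\psi$, there is therefore at most one mating of $p$ and $\rho$. We denote it by $p\sqcup\rho$.
\end{rem}

\begin{rem}\label{invariance}
Whether a holomorphic fixed point is attracting, repelling or indifferent is a topological property. Also, the cusps of a polynomial are repelling or parabolic, and a parabolic point attracts nearby points of $K(p)$. Hence if $\sigma=p\sqcup\rho$, then $\sigma\in\mathcal S^*(\rho)$ if and only if $p\in\mathcal C_d^*$.
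\end{rem}

\begin{rem}
Let $\rho'=\tau\circ\rho\circ\tau^{-1}$, and let $\sigma$ be a Schwarz map for $\rho$. The Beltrami coefficient of $\tau\circ\psi^{-1}$, extended by zero to $K(\sigma)$, is $\sigma$-invariant. Conjugating by a normalized integrating map gives a Schwarz map for $\rho'$. This operation is a bijection $\mathcal S^*(\rho)\to\mathcal S^*(\rho')$, and it respects matings by (D2). So we may assume from now on that $\rho$ is regular.
\end{rem}

\section{Topology of the Filled Julia Set}\label{top_sec}

From here on, $f$ is the map of Notation \ref{model} for some $p\in\mathcal C_d^*$ or some $\sigma\in\mathcal S^*(\rho)$.

Call a fixed point \emph{topologically repelling} if it has arbitrarily small Jordan neighborhoods $O$ on which $f$ is injective and $\overline O\subset f(O)$. Every cusp $b$ has this property. Indeed, $f$ has a local inverse $h$ at $b$, and $b$ is the only point whose orbit stays in a small closed disc $D$ about $b$. The sets $D_n:=\bigcap_{j\leq n}f^{-j}(D)$ are thus compact neighborhoods shrinking to $b$, and $h(D_n)\subset D_{n+1}$ for large $n$. So $b$ is an asymptotically stable fixed point of $h$, which gives the claim. It follows that $f$ has finitely many fixed points.

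We use the following special case of a theorem of Blokh, Fokkink, Mayer, Oversteegen and Tymchatyn.

\begin{thm}[{\cite[\S7.4]{BFMOT}}]\label{fixed}
Let $F:\C\to\C$ be an orientation-preserving branched covering of finite degree with finitely many fixed points. Let $Y$ be a full continuum with $F(Y)\subset Y$. Suppose that every fixed point in $Y$ is topologically repelling, and is the endpoint of an arc from $\infty$ in $\C\setminus Y$ that $F$ maps homeomorphically onto itself, moving points towards $\infty$. Then $Y$ is a point.
\end{thm}

For polynomials with all cycles repelling, the next proposition is essentially due to Kiwi \cite{Ki}.

\begin{prop}\label{nest}
There is a closed connected set $\G\subset\Ch\setminus\Sigma$ containing a neighborhood of $\infty$, with $f(\G)\subset\G$ and $\G\cap\partial K$ finite, that has the following property. For every cusp $b$, the component $V_n(b)$ of $\Ch\setminus f^{-n}(\G)$ containing $b$ has diameter tending to $0$ as $n\to\infty$.
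\end{prop}

\begin{proof}
Let $a\in K$ be an attracting fixed point, with immediate basin $\mathcal A$. Then $\mathcal A$ is a component of $\inter K$, and $f|_{\mathcal A}$ is conjugate to a Blaschke product. Each periodic point of the Blaschke product on $\T$ is the end of a periodic curve with fundamental segments of bounded hyperbolic length. As in Proposition \ref{landing}, the corresponding curve in $\mathcal A$ lands at a periodic point of $f$. By the snail lemma \cite[\S16]{M}, this point is repelling, parabolic, or a cusp. Different points of $\T$ give different landing points, because $K$ is full. There are finitely many parabolic cycles, because each attracts a critical point. So we can choose two such curves landing at distinct repelling periodic points outside $\Sigma$.

Let $\G$ be the union of the following sets, where Proposition \ref{landing} provides the rays:
\begin{itemize}
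\item the disc $\Psi(\{|w|\leq1/2\})$;
\item for each attracting fixed point $a\in K$, a small forward invariant closed disc about $a$, the forward orbits of the two curves just chosen and of their landing points, and cycles of rays landing at these points;
\item each repelling fixed point outside $\Sigma$ at which no fixed ray lands, together with a cycle of rays landing there.
\end{itemize}
All the stated properties are clear except the last.

Let $Y_0:=\bigcap_n\overline{V_n(b)}$. This is a continuum with $f(Y_0)\subset Y_0$. It misses $I$ and the basins $\mathcal A$, since their points eventually enter the interior of $\G$. Let $Y\subset K$ be the union of $Y_0$ with its bounded complementary components. As $f$ is open and proper, $f(Y)\subset Y$.

Suppose that an attracting fixed point $a$ lies in $Y$. Then $\mathcal A$ lies in a bounded component of $\C\setminus Y_0$. This component is contained in $\inter K$, so it equals $\mathcal A$, and $\partial\mathcal A\subset Y_0$. On the other hand, $\G$ contains a Jordan curve made of an arc through $\mathcal A$, two rays, and $\infty$. Each side of this curve meets both $\mathcal A$ and $I$, and hence meets $\partial\mathcal A$. But $V_0(b)$ lies on one side, so $Y_0$ misses the other. This is a contradiction.

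Suppose next that $Y$ contains a repelling fixed point $x\notin\Sigma$ at which no fixed ray lands. The chosen cycle of rays cuts the plane into at least two sectors at $x$, and $Y\setminus\{x\}$ lies in one of them. As $b\in Y$, the set $Y\setminus\{x\}$ accumulates at $x$. Near $x$, however, $f$ moves every sector to a different one. This contradicts $f(Y)\subset Y$.

Thus every fixed point in $Y$ is topologically repelling and is the landing point of a fixed ray. By Theorem \ref{fixed}, $Y=\{b\}$.
\end{proof}

\begin{notation}
A \emph{piece of depth $n$} is a component of $\Ch\setminus f^{-n}(\G)$. The set $f^{-n}(\G)$ is connected, since each of its components contains $f^{-n}(\infty)=\{\infty\}$. So pieces are bounded and simply connected. The map $f$ sends a piece of depth $n+1$ properly onto a piece of depth $n$. If two pieces meet, the deeper one is contained in the other.

Put $V_n:=\bigcup_{b\in\Sigma}V_n(b)$ and $E_n:=\bigcup_{k\geq0}f^{-k}(V_n)$. After replacing $\G$ by an iterated preimage, we may assume that:
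\begin{itemize}
\item the pieces $V_0(b)$ are distinct;
\item $f:V_{n+1}\to V_n$ is a homeomorphism for every $n\geq0$;
\item each critical orbit of $f$ either avoids $V_0$ or meets every $V_n$.
\end{itemize}
Fix $\ell$ with $\overline{V_\ell}\subset V_0$. Then $\overline{V_{2\ell}}\subset V_\ell$.

By Proposition \ref{g} there is $t_1\geq t_0$ with $\Psi(S(t_1))\subset V_0$. Pulling back gives
\begin{equation}\label{sector_in}
\overline{\Psi(S(t_1+2n))}\subset V_n\quad\text{for all }n\geq0 .
\end{equation}
With Proposition \ref{H}(3), this gives a constant $C_1$ such that
\begin{equation}\label{dil_bound}
(\dil H)\circ\Psi^{-1}\leq C_1(n+1)\quad\text{on }I\setminus E_n .
\end{equation}
\end{notation}

The following bounds on first entry maps are of a kind familiar from the theory of nice sets; compare \cite{RL}.

\begin{prop}\label{entry}
There is a constant $\delta$ with the following properties.
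\begin{enumerate}
\item Suppose that $z$ first enters $V_n$ at time $k\geq0$, and let $U$ be the piece of depth $n+k$ containing $z$. Then $U$ is a component of $E_n$, all its points first enter $V_n$ at time $k$, and $\deg f^k|_U\leq\delta$.
\item Suppose that $z$ first enters $V_{2\ell}$ at time $k\geq0$, and let $U''$ be the piece of depth $k$ containing $z$. Then $f^j(U'')\cap V_{2\ell}=\emptyset$ for $0\leq j\leq k-2\ell$, and $\deg f^k|_{U''}\leq\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $f^j(U)$ met $V_n$ for some $j<k$, it would lie in $V_n$, contrary to the choice of $k$. So the entry time is constant on $U$. Such pieces therefore partition $E_n$. Moreover $U,\dots,f^k(U)$ are disjoint, so each critical point lies in at most one of them.

(2) Suppose that $f^j(U'')$ meets $f^{-i}(V_{2\ell})$, where $k-j\geq2\ell+i$. Comparing depths, we see that it lies in $f^{-i}(V_{2\ell})$. Then $f^{j+i}(z)\in V_{2\ell}$ with $j+i<k$, which is impossible. The case $i=0$ is the first assertion.

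A critical point in $f^j(U'')$ has an orbit that meets $V_0$, and hence meets $V_{2\ell}$. It does so within a time $i_0$ that depends only on $f$ and $V_{2\ell}$. So $f^j(U'')$ can contain a critical point only when $k-j<2\ell+i_0$.
\end{proof}

\section{David Surgery}\label{david_sec}

\begin{rem}\label{distortion}
Let $F:O'\to O$ be a proper $A$-quasiregular map of degree at most $A$ between bounded simply connected domains. In the hyperbolic metrics:
\begin{enumerate}
\item $F$ is uniformly continuous;
\item a connected set whose image has diameter at most $R$ has bounded diameter.
\end{enumerate}
The bounds depend only on $A$ and $R$. Indeed, after uniformization $F$ is a quasiconformal homeomorphism of $\D$ followed by a Blaschke product. For the Blaschke product, (1) is the Schwarz lemma. For (2), note that the set where its modulus is at most $r<1$ is covered by the pseudo-hyperbolic discs of radius $r^{1/A}$ about its zeros.
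\end{rem}

For each cusp $b$ fix a closed disc $B_b\subset V_{2\ell}(b)\cap I$, and let $B:=\bigcup_bB_b$. The orbit of $B$ escapes uniformly, so it avoids $V_{M-2\ell}$ for some $M\geq2\ell$.

We now prove the area estimate. For Theorem \ref{A} one may take $\chi$ to be the identity; the general form is needed in Section \ref{straight_sec}.

\begin{thm}\label{area}
For every $R\geq1$ there are $C,\alpha>0$ with the following property. Let $N\geq2\ell$, and let $\chi$ be a quasiconformal homeomorphism of $\C$ such that
\begin{enumerate}
\item[(a)] $\chi\circ f\circ\chi^{-1}$ is $(1+R/N)$-quasiregular, and is holomorphic outside $\chi(f^{-1}(V_N))$;
\item[(b)] $\area\chi(E_0)\leq R$;
\item[(c)] for every cusp $b$, in the hyperbolic metric of $\chi(V_0(b))$, the set $\chi(V_{2\ell}(b))$ has diameter at most $R$ and $\chi(B_b)$ contains a ball of radius $1/R$.
\end{enumerate}
Then $\area\chi(E_n)\leq Ce^{-\alpha n}$ for all $n\leq N$.
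\end{thm}

\begin{proof}
We work in the image plane and omit $\chi$ from the notation. Constants do not depend on $\chi$, $N$ or $n$.

Fix $n\leq N$ and $z\in E_{n+M}$. Let $k$ be the first entry time of $z$ to $V_n$, and let $U$ be the component of $E_n$ containing $z$. Then
\begin{equation}\label{shift} f^{k+n}(U\cap E_{n+M})\subset E_M . \end{equation}
Indeed, a point of $U$ can enter $V_{n+M}$ only at a time $j\geq k$, and if $j\leq k+n$, it is still in $V_M$ at time $k+n$.

In particular $y:=f^{k+n}(z)$ lies in $E_{2\ell}$. Let $k'$ be its first entry time to $V_{2\ell}$, and let $O$ be the piece of depth $k+n+k'$ containing $z$. For some cusp $b$, the map
\[ F:=f^{k'}\circ f^n\circ f^k:O\to V_0(b) \]
is proper and sends $z$ into $V_{2\ell}(b)$. By Proposition \ref{entry}, and since $f^n$ is injective on $V_n$, the degree of $F$ is at most $\delta^2$. The same proposition shows that at most $n+2\ell+1$ of the successive images of $O$ under $F$'s factors meet $V_N$. By (a), $F$ is therefore quasiregular with constant
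\[ (1+R/N)^{n+2\ell+1}\leq e^{3R} . \]

We claim that
\begin{equation}\label{hole} O\cap F^{-1}(B)\subset E_n\setminus E_{n+M} . \end{equation}
Let $z'$ belong to the left side, and put $y':=f^{k+n}(z')$. For $j\leq k'-2\ell$ we have $f^j(y')\notin V_{2\ell}$, by Proposition \ref{entry}(2). If $f^j(y')\in V_M$ for a larger $j$, then the orbit of $f^{k'}(y')\in B$ would meet $V_{M-2\ell}$, contrary to the choice of $M$. Hence $y'\notin E_M$. Since $O\subset U$, the claim follows from \eqref{shift}.

By (c) and Remark \ref{distortion}, the set $O\cap F^{-1}(B)$ contains a hyperbolic ball of definite radius at bounded hyperbolic distance from $z$. By Koebe's theorem and \eqref{hole}, there is a round disc centered at $z$ in which $E_n\setminus E_{n+M}$ has density at least some $c>0$. This holds for every $z\in E_{n+M}$, so Vitali's covering lemma gives
\[ \area E_{n+M}\leq25c^{-1}\area(E_n\setminus E_{n+M}) . \]
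Thus $\area E_{n+M}\leq(1+c/25)^{-1}\area E_n$ for all $n\leq N$. The theorem now follows from (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $p\in\mathcal C_d^*$. Let $\mu$ be the Beltrami coefficient of $H\circ\Psi_p^{-1}$ on $I$, extended by zero to $K$. For a suitable $R$, Theorem \ref{area} applies to $\chi=\mathrm{id}$ and every $N$. By \eqref{dil_bound} and (D1), there is then a David homeomorphism $\phi$ with coefficient $\mu$.

The map $\psi:=\phi\circ\Psi_p\circ H^{-1}$ is conformal on $\D$. After post-composing $\phi$ with a M\"obius map, we have $\psi(w)=1/w+O(w)$. By Propositions \ref{H}(1) and \ref{g}(1), $\psi|_\Pi$ has limits at the vertices, and they form the set $\phi(\Sigma)$. Define
\[ \sigma:=\phi\circ p\circ\phi^{-1}\ \text{ on }\phi(K),\qquad \sigma:=\psi\circ\rho\circ\psi^{-1}\ \text{ on }\psi(\D\setminus\Pi) . \]
The conditions of Definition \ref{mating} hold by construction. It remains to check that $\sigma$ is meromorphic near $\phi(K\setminus\Sigma)$ and continuous at $\phi(\Sigma)$.

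A point of $K\setminus\Sigma$ has a neighborhood disjoint from $\Sigma\cup\Psi_p(L\cup S(t_0))$. On this neighborhood $\sigma\circ\phi=\phi\circ p$, by Proposition \ref{H}(1). Suppose that $p$ is holomorphic. Away from its critical points, $\phi\circ p$ is locally a David homeomorphism. Its coefficient equals $\mu$ on $I$, because $\sigma$ is holomorphic on $\phi(I)$, and it vanishes almost everywhere on $K$. By (D1), $\sigma$ is holomorphic off a finite set, which is removable. In the anti-holomorphic case we apply the same argument to $\overline{\phi\circ p}$.

Near a cusp, $\sigma=\phi\circ p\circ\phi^{-1}$ outside $\psi(H(S(t_0)))$. By \eqref{formula}, $\rho$ maps $H(S(t+1))\setminus\Pi$ into $H(S(t))$. The sets $\psi(H(S(t)))$ shrink to the cusps as $t\to\infty$, so $\sigma$ is continuous there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qd}]
The components of $\Omega:=\Ch\setminus\overline{\psi(\Pi)}$ are simply connected, because the complement of $\Omega$ is connected. Since $\rho^-$ is the identity on $\partial\Pi$, in the first case $\sigma$ is the identity on $\partial\Omega$. In the second case $\mu$ is symmetric, so $\psi$ commutes with conjugation. Since $\rho^+(w)=\overline w$ on $\partial\Pi$, we get $\sigma(z)=\overline z$ on $\partial\Omega$.
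\end{proof}

\section{Straightening}\label{straight_sec}

Fix $\sigma\in\mathcal S^*(\rho)$. Let $\nu$ be the Beltrami coefficient of $\Psi^{-1}$ on $I$, extended by zero to $K$. It is $g$-invariant. It does not satisfy David's condition, because the set $\Psi(S(t))$, on which its dilatation is at least of order $t$, shrinks too slowly. We therefore truncate $\nu$, and show that the \emph{inverses} of the integrating maps are uniformly David.

\begin{notation}
Let $A_N:=2(a+t_1+2N+2)\log d$. Let $\nu_N$ have the same argument as $\nu$, with its dilatation cut off at $A_N$. Let $\chi_N$ be a quasiconformal map with coefficient $\nu_N$. Then $\chi_N\circ\Psi$ is conformal on discs exhausting $\D$ as $N\to\infty$. We consider only large $N$, and normalize so that $\chi_N\circ\Psi(w)=1/w+O(w)$.

After passing to a subsequence, $\chi_N\circ\Psi$ converges locally uniformly to a univalent map $\Psi_\infty$ on $\D$. In particular the sets $\chi_N(\Ch\setminus\G)$ are uniformly bounded.
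\end{notation}

\begin{prop}\label{almost}
The maps $\chi_N$ satisfy conditions \emph{(a)} and \emph{(b)} of Theorem \ref{area}, with $R$ independent of $N$. Moreover $\dil(\chi_N\circ g\circ\chi_N^{-1})\to1$ uniformly.
\end{prop}

\begin{proof}
Condition (b) holds because $E_0\cap\G=\emptyset$. The map $g$ preserves $\nu_N$ wherever $g$ is conformal or anti-conformal. It also preserves $\nu_N$ at $z$ if no truncation occurs at $z$ or at $g(z)$. For large $N$, this leaves only the set $\Psi(S(t_1+2N+2))$.

On that set, $\nu$ is a constant structure in the coordinates $(t,\theta)$. By \eqref{formula}, $\nu_N$ differs from $\nu$ by a stretch along a coordinate axis, with factor
\[ \kappa(t):=\max\{1,\ 2(a+t)(\log d)/A_N\} . \]
Since $g$ lowers $t$ by one, its dilatation with respect to $\nu_N$ is
\[ \kappa(t)/\kappa(t-1)\leq1+2(\log d)/A_N . \]
Condition (a) now follows from \eqref{sector_in}.
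\end{proof}

Condition (c) is the main point. The annuli $V_\ell(b)\setminus\overline{V_{2\ell}(b)}$ contain infinitely many preimages of the sectors, so their moduli might degenerate under $\chi_N$. We rule this out by surrounding each such preimage with a pullback of the same annuli. The metric we use is modeled on Schramm's transboundary extremal length \cite{S}.

\begin{thm}\label{modulus}
Let $W_N$ be the modulus of the family of paths joining $\chi_N(\overline{V_{2\ell}})$ to $\chi_N(\partial V_\ell)$. Then $\sup_NW_N<\infty$.
\end{thm}

\begin{proof}
Each $W_N$ is finite, since the two compact sets are disjoint. Steps 1--3 take place in the dynamical plane of $\sigma$. The constants $C,c$ depend neither on $N$ nor on the parameter $\varepsilon$ introduced below.

\medskip\noindent\emph{Step 1: islands and collars.}
Write $E:=E_{2\ell}$, and call its components \emph{islands}. For an island $U$ with entry time $k$, let $U\subset U'\subset U''$ be the pieces of depths $k+2\ell$, $k+\ell$ and $k$. We call $U'$ the \emph{collar} of $U$. A collar determines $k$, because $V_\ell(b)$ meets $I$ and so is not periodic.

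The set $Z\setminus V_{2\ell}$ is compact in $I$, so it meets no piece of large depth. By Propositions \ref{g}(2) and \ref{entry}(2), all but boundedly many steps of $f^k:U''\to V_0(b)$ are holomorphic. This map therefore has bounded degree and bounded dilatation. By Remark \ref{distortion},
\begin{equation}\label{shape}
\begin{gathered}
\text{in the hyperbolic metric of $U''$, the collar $U'$ has bounded diameter,}\\
\text{and $U$ contains a ball of definite radius.}
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: a test function.}
The set $X:=\partial V_\ell\cap\partial K$ is finite, by Proposition \ref{nest}. The orbit of a point of $\partial V_\ell$ stays in $f^{-\ell}(\G)$, which is disjoint from $\overline{V_{2\ell}}$. So the closure of each island misses $\partial V_\ell$. Since the iterates of $f$ are equicontinuous off $\partial K$, we also have $\overline E\cap\partial V_\ell\subset X$.

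For small $\varepsilon>0$ put
\[ r(z):=\dist(z,X),\qquad u(z):=\min\Big\{1,\ \frac{\log^+(\varepsilon/r(z))}{\log(1/\varepsilon)}\Big\} . \]
The set $E\cap\{r\geq\varepsilon^2\}$ is at a distance $\eta>0$ from $\partial V_\ell$. Define
\[ v(z):=\min\{1-u(z),\ \dist(z,\C\setminus V_\ell)/\eta\} . \]
This function is Lipschitz. It equals $1$ on $\overline{V_{2\ell}}$, vanishes outside $V_\ell$, and equals $1-u$ on $E\cap V_\ell$.

Let $\mathcal Q$ be the set of collars of those islands in $V_\ell$ on which $u$ is not constant. Only finitely many islands have entry time $k\leq\ell$, and for small $\varepsilon$ the function $u$ vanishes on them. So the islands in question satisfy $U''\subset V_\ell$. For $Q\in\mathcal Q$, let $a_Q$ be the oscillation of $u$ on $Q$.

\medskip\noindent\emph{Step 3: the oscillations are small.}
Two collars are nested or disjoint. Let $\mathcal Q_j$ consist of those $Q\in\mathcal Q$ that are strictly contained in exactly $j$ members of $\mathcal Q$. The members of $\mathcal Q_j$ are pairwise disjoint. We claim that
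\begin{equation}\label{small}
\sum_{j\geq0}\Big(\sum_{Q\in\mathcal Q_j}a_Q^2\Big)^{1/2}\leq\frac{C}{\sqrt{\log(1/\varepsilon)}} .
\end{equation}

Let $\lambda$ be the measure $r^{-2}\,dx\,dy$, and let $Q=U'\in\mathcal Q$. The simply connected domain $U''$ misses $X$. By \eqref{shape} and Koebe's theorem, $r$ varies by a bounded factor on $Q$, and $(\diam Q)^2\leq C\area U$. Hence
\begin{equation}\label{lambda}
a_Q^2\leq\frac{C\lambda(Q)}{\log^2(1/\varepsilon)},\qquad \lambda(U)\geq c\,\lambda(Q) .
\end{equation}
Also $Q\subset\{\varepsilon^2/C\leq r\leq C\varepsilon\}$. So the numbers $\lambda_j:=\sum_{Q\in\mathcal Q_j}\lambda(Q)$ are non-increasing and at most $C\log(1/\varepsilon)$.

Suppose that $Q=U'\in\mathcal Q_j$ contains $\tilde Q\in\mathcal Q_{j+\ell+1}$. Then $\tilde Q$ is deeper than $U$. If it met $U$, it would lie in $U$, and so would its own island. This is impossible, since distinct islands are disjoint. By \eqref{lambda} it follows that $\lambda_{j+\ell+1}\leq(1-c)\lambda_j$. Summing the resulting geometric series gives \eqref{small}.

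\medskip\noindent\emph{Step 4: an admissible metric.}
We now pass to the image plane of $\chi_N$, keeping the same names for sets and functions. By \eqref{dil_bound}, $\dil\chi_N$ is bounded off $E$, independently of $N$. So the metric $\varrho_0:=|\nabla v|\,1_{\C\setminus E}$ satisfies $\|\varrho_0\|_2\leq C(\varepsilon)$, where $C(\varepsilon)$ does not depend on $N$.

Choose an admissible metric of area at most $2W_N$ for the family defining $W_N$. For $Q\in\mathcal Q$, let $\varrho_Q$ be its pullback under $f^k:Q\to V_\ell$, extended by zero. By Propositions \ref{entry}(2) and \ref{almost}, this map has bounded degree and dilatation in the new plane as well. Hence $\|\varrho_Q\|_2^2\leq CW_N$. Every path from an island with collar $Q$ to $\partial Q$ has $\varrho_Q$-length at least $1$. Here and below we discard a family of paths of modulus zero, so that by Fuglede's theorem $v$ and the iterates of $f$ are absolutely continuous on the remaining paths.

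We claim that
\[ \varrho:=\varrho_0+\sum_{Q\in\mathcal Q}a_Q\varrho_Q \]
is admissible. Let $\gamma$ join $\overline{V_{2\ell}}$ to $\partial V_\ell$, so that $v(\gamma)=[0,1]$. The set $v(\gamma\setminus E)$ has length at most $\int_\gamma\varrho_0$. The islands on which $v$ is constant contribute only countably many values. The islands with a given collar $Q\in\mathcal Q$ contribute a set of length at most $a_Q$. If $\gamma$ meets one of them, it must afterwards leave $Q$ in order to reach $\partial V_\ell$, so $\int_\gamma\varrho_Q\geq1$. Adding up these contributions gives $\int_\gamma\varrho\geq1$.

The metrics $\varrho_Q$ with $Q\in\mathcal Q_j$ have disjoint supports. So by \eqref{small},
\[ \sqrt{W_N}\leq\|\varrho\|_2\leq C(\varepsilon)+\frac{C}{\sqrt{\log(1/\varepsilon)}}\,\sqrt{W_N} . \]
Fix $\varepsilon$ so small that the last coefficient is at most $1/2$. Then $W_N\leq4C(\varepsilon)^2$.
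\end{proof}

\begin{cor}\label{uniform}
The maps $\phi_N:=\chi_N^{-1}$ are David homeomorphisms with constants independent of $N$.
\end{cor}

\begin{proof}
By Theorem \ref{modulus}, the sets $\chi_N(V_{2\ell}(b))$ have bounded hyperbolic diameter in $\chi_N(V_\ell(b))$, and hence in $\chi_N(V_0(b))$. The latter domains are uniformly bounded. The sets $\chi_N(B_b)$ contain round discs of a definite radius, because $\chi_N\to\Psi_\infty\circ\Psi^{-1}$ on $I$. So condition (c) holds uniformly, and Theorem \ref{area} gives $\area\chi_N(E_n)\leq Ce^{-\alpha n}$ for $n\leq N$.

By \eqref{dil_bound}, the set $\{\dil\phi_N>C_1(n+1)\}$ lies in $\chi_N(E_n)$. If we enlarge $C_1$ so that $A_N\leq C_1N$, this set is empty for $n\geq N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We first prove existence. Any three distinct points of $I$ have images under $\chi_N$ that converge to distinct points. By Corollary \ref{uniform} and (D3), a subsequence of $\phi_N$ converges uniformly to a David homeomorphism $\phi$, and $\phi\circ\Psi_\infty=\Psi$.

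Put $p:=\phi^{-1}\circ g\circ\phi$. By Proposition \ref{almost}, $p$ is a uniform limit of quasiregular maps whose dilatation tends to $1$. It has degree $d$, and $p^{-1}(\infty)=\{\infty\}$. So $p$ is a polynomial. Its basin of infinity is $\phi^{-1}(I)=\Psi_\infty(\D)$, and $p\circ\Psi_\infty=\Psi_\infty\circ m$. Thus $p$ is monic and centered, its Julia set is connected, and $\Psi_p=\Psi_\infty$. This gives conditions (1) and (3) of Definition \ref{mating}.

We turn to condition (2). Let $J_N$ be the Jacobian of $\phi_N$. From $|D\phi_N|^2=J_N\dil\phi_N$, H\"older's inequality and Corollary \ref{uniform}, the derivatives $D\phi_N$ are bounded in $L^{3/2}_{\rm loc}(\C)$. So they converge weakly to $D\phi$. Since $\overline\partial\phi_N=0$ almost everywhere off $\chi_N(I)$, the Cauchy--Schwarz inequality gives
\[ \int_{K(p)}|\overline\partial\phi_N|\leq\Big(\int_{K(p)}\dil\phi_N\Big)^{1/2}\area\big(\phi_N(K(p))\cap I\big)^{1/2} . \]
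The first factor is bounded. The second tends to $0$, because the sets $\phi_N(K(p))$ lie in neighborhoods shrinking to $K(\sigma)$. Hence $\overline\partial\phi=0$ almost everywhere on $K(p)$, and $\sigma=p\sqcup\rho$.

For uniqueness, suppose that $\sigma$ is also the mating of $\tilde p$ and $\rho$, by means of $\tilde\phi$. For a smooth function $u$ and a compact set $A\subset\C$, a change of variables gives
\[ \int_A|D(u\circ\phi)|\leq\|Du\|_{L^2(\phi(A))}\Big(\int_A\dil\phi\Big)^{1/2} . \]
By (D2), we may approximate $\tilde\phi^{-1}$ by smooth functions, locally uniformly and in $W^{1,2}_{\rm loc}$. It follows that $h:=\tilde\phi^{-1}\circ\phi$ belongs to $W^{1,1}_{\rm loc}$ and obeys the chain rule almost everywhere. By (D2) and condition (2), $\overline\partial h=0$ almost everywhere on $K(p)$. Outside $K(p)$ we have $h=\Psi_{\tilde p}\circ\Psi_p^{-1}$, which is conformal and equals $z+O(1/z)$ at $\infty$. By Weyl's lemma $h$ is the identity, so $\tilde p=p$.

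Together with Theorem \ref{A} and Remark \ref{invariance}, this shows that $p\mapsto p\sqcup\rho$ is a bijection $\mathcal C_d^*\to\mathcal S^*(\rho)$.
\end{proof}

\section{Remarks}\label{remarks_section}\label{remarks_sec}

We have not treated the maps with an indifferent cycle of period $1$ or $2$. The geometrically finite ones among them are covered by \cite{LLM}. Our hypothesis enters the constructions only through Proposition \ref{nest}, so both surgeries work for any map that satisfies its conclusion. That conclusion fails when a cusp of $p$ is parabolic, and a different argument is needed there. When the cusps are repelling and $p^2$ has a Cremer or Siegel fixed point, what is missing is an invariant set that separates this point from the cusps.

The uniqueness in Theorem \ref{B} refers to Definition \ref{mating}. If one asks only for a topological conjugacy that is conformal on the interior of the filled Julia set, then uniqueness would in particular exclude invariant line fields on the Julia set. We make no such claim.

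Finally, we have said nothing about continuity. The bijection between geometrically finite maps is known to be discontinuous in general \cite{LLM}. It would be interesting to determine the points of $\mathcal C_d^*$ at which $p\mapsto p\sqcup\rho$ is continuous. A first step would be a version of Theorem \ref{area} that is locally uniform in $p$. Our proof does not give this, because the degree bound in Proposition \ref{entry}(2) depends on how long the critical orbits take to reach $V_{2\ell}$.

\begin{thebibliography}{BFMOT}

\bibitem[AS]{AS} D. Aharonov and H. S. Shapiro, \emph{Domains on which analytic functions satisfy quadrature identities}, J. Analyse Math. 30 (1976).

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem[BFMOT]{BFMOT} A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen and E. Tymchatyn, \emph{Fixed point theorems for plane continua with applications}, Mem. Amer. Math. Soc. 224 (2013); arXiv:1004.0214.

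\bibitem[BH]{BH} S. Bullett and P. Ha\"issinsky, \emph{Pinching holomorphic correspondences}, Conform. Geom. Dyn. 11 (2007).

\bibitem[BL]{BL} S. Bullett and L. Lomonaco, \emph{Mating quadratic maps with the modular group II}, Invent. Math. 220 (2020); \emph{III}, Adv. Math. (2024).

\bibitem[BP]{BP} S. Bullett and C. Penrose, \emph{Mating quadratic maps with the modular group}, Invent. Math. 115 (1994).

\bibitem[Dav]{D} G. David, \emph{Solutions de l'\'equation de Beltrami avec $\|\mu\|_\infty=1$}, Ann. Acad. Sci. Fenn. Ser. A I Math. 13 (1988).

\bibitem[Ha\"i]{H} P. Ha\"issinsky, \emph{Chirurgie parabolique}, C. R. Acad. Sci. Paris S\'er. I Math. 327 (1998).

\bibitem[HK]{HK} S. Hencl and P. Koskela, \emph{Regularity of the inverse of a planar Sobolev homeomorphism}, Arch. Ration. Mech. Anal. 180 (2006).

\bibitem[Kiw]{Ki} J. Kiwi, \emph{Real laminations and the topological dynamics of complex polynomials}, Adv. Math. 184 (2004).

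\bibitem[Laz]{Laz} K. Lazebnik, \emph{Quadrature domains and the real quadratic family}, arXiv:2010.00706.

\bibitem[LLMM]{LLMM} S.-Y. Lee, M. Lyubich, N. Makarov and S. Mukherjee, \emph{Dynamics of Schwarz reflections: the mating phenomena}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[LLM]{LLM} Y. Luo, M. Lyubich and S. Mukherjee, \emph{A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences}, arXiv:2408.00204.

\bibitem[LMM1]{LMM1} Y. Luo, M. Mj and S. Mukherjee, \emph{Combining cusped triangle groups with Blaschke products: commensurable matings}, arXiv:2607.07886.

\bibitem[LMM2]{LMM2} Y. Luo, M. Mj and S. Mukherjee, \emph{Mateability of Fuchsian lattices with polynomials, and failure of algebraicity}, arXiv:2611.25006.

\bibitem[LMMN]{LMMN} M. Lyubich, S. Merenkov, S. Mukherjee and D. Ntalampekos, \emph{David extension of circle homeomorphisms, welding, mating, and removability}, Mem. Amer. Math. Soc. (2025).

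\bibitem[Mil]{M} J. Milnor, \emph{Dynamics in One Complex Variable}, third edition, Princeton University Press, 2006.

\bibitem[MM]{MM} M. Mj and S. Mukherjee, \emph{Combining rational maps and Kleinian groups via orbit equivalence}, Proc. Lond. Math. Soc. 126 (2023).

\bibitem[PR]{PR} C. L. Petersen and P. Roesch, \emph{The parabolic Mandelbrot set}, arXiv:2107.09407.

\bibitem[RL]{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[Sch]{S} O. Schramm, \emph{Transboundary extremal length}, J. Anal. Math. 66 (1995).

\bibitem[Tuk]{T} P. Tukia, \emph{Compactness properties of $\mu$-homeomorphisms}, Ann. Acad. Sci. Fenn. Ser. A I Math. 16 (1991).

\end{thebibliography}

\end{document}
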